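\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Kos}{Kos}
\def\GL{{\rm GL}}\def\sgn{{\rm sgn}}\def\gr{{\rm gr}}\def\Gm{\mathbb G_m}
\def\bT{\mathbf T}\def\bS{\mathbf S}\def\bJ{\mathbf J}\def\bk{\mathbf k}\def\one{\mathbf 1}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cI{\mathcal I}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cW{\mathcal W}
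\def\fX{\mathfrak X}\def\fY{\mathfrak Y}\def\fC{\mathfrak C}\def\fp{\mathfrak p}
\def\ft{\mathfrak t}\def\pH{{}^p\mathcal H}

\title{Mixed Poincar\'e series of character varieties\\ of non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stack of representations in $\GL_n$ of the fundamental group of a closed non-orientable surface. Letellier and Rodriguez-Villegas found its $E$-series by counting points. We determine its whole mixed Poincar\'e series, for every such surface and every $n$. The answer is a plethystic expression in three explicit sums over partitions. In the proof, the Frobenius--Schur formula is replaced by a calculation with character sheaves at the torus fixed points of the Hilbert scheme of the plane.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $K$ is an algebraic closure of a finite field of odd characteristic. Fix $r\geq1$, write $\varrho=r-2$, and let $\Sigma$ be the closed surface with $r$ crosscaps. The local systems of rank $n$ on $\Sigma$ form the stack
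$$
\cM_{\varrho,n}=\left[\{(g_1,\dots,g_r)\in\GL_n(K)^r\mid g_1^2\cdots g_r^2=1\}/\GL_n\right].
$$
Its mixed Poincar\'e series is
$$
{\rm H}_c(\cM_{\varrho,n};q,t)=\sum_{i,m}\dim\gr^W_mH^i_c(\cM_{\varrho,n},\overline{\mathbb Q}_\ell)\,q^{m/2}t^i .
$$
Letellier and Rodriguez-Villegas \cite[Theorem 1.1]{LRV} computed the value at $t=-1$, which is the $E$-series. The stack is in general singular and its cohomology is not pure, so this value does not give the Betti numbers. In this paper we compute the series in both variables.

\subsection{Mixed Poincar\'e series of $\cM_{\varrho,n}$}

Products below run over the boxes of a partition $\lambda$, with arm $a$ and leg $l$. Let $o(\lambda)$ be the number of columns of odd length, and let $\epsilon$ be a variable with $\epsilon^2=1$. Put
\begin{align*}
\omega_\lambda&=(-1)^{r|\lambda|}\,z^{o(\lambda)}\,
\frac{\prod(z^{2a+1}-w^{2l+1})^{r-1}}
{\prod_{l\text{ even}}(z^{2a+2}-w^{2l})\prod_{l\text{ odd}}(z^{2a}-w^{2l+2})},\\
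\tilde\omega_\lambda&=\prod
\frac{(z^{2a+1}-w^{2l+1})^{r-1}(z^{2a+1}-\epsilon w^{2l+1})^{r-1}}
{(z^{2a+2}-\epsilon^lw^{2l})(z^{2a}-\epsilon^{l+1}w^{2l+2})},
\end{align*}
and form the generating functions
$$
\Omega=\sum_\lambda\omega_\lambda T^{|\lambda|},\qquad
\Omega_0=\sum_{o(\lambda)=0}\omega_\lambda T^{|\lambda|},\qquad
\tilde\Omega=\sum_\lambda\tilde\omega_\lambda T^{2|\lambda|}.
$$
The plethystic operations $\Log$ and $\Exp$ act on all of $z,w,\epsilon,T$. We write $(f+\epsilon g)_+=f$ when $f,g$ do not involve $\epsilon$. The following is proved in \S\ref{proof}.

\begin{theorem}\label{main}
For every $r\geq1$,
$$
\sum_{n\geq0}(-z)^{-\varrho n^2}\,{\rm H}_c(\cM_{\varrho,n};w^{-2},-zw)\,T^n=\Exp(\mathbb W_\varrho),
$$
where
$$
\mathbb W_\varrho=2\Log\Omega+2(zw-1)\Log\Omega_0+
\left((z^2-2zw-\epsilon z^2w^2)\Log\tilde\Omega\right)_+ .
$$
\end{theorem}

In particular ${\rm H}_c(\cM_{\varrho,n};q,t)$ is a rational function. In rank two the theorem reads
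\begin{equation}\label{rank2}
z^{-4\varrho}\,{\rm H}_c(\cM_{\varrho,2};w^{-2},-zw)=2\omega_{(2)}+\omega_{(1)}^2+2zw\,\omega_{(1^2)}
+\left((z^2-2zw-\epsilon z^2w^2)\,\tilde\omega_{(1)}\right)_+ .
\end{equation}
Here are the first terms for small $\varrho$.

\medskip\noindent(i) $\varrho=-1$. We find
$$
\mathbb W_{-1}=\frac{-2zT+z^2T^2}{z^2-1}+O(T^3).
$$
This agrees with $\cM_{-1,n}=\coprod_{i+j=n}{\rm B}(\GL_i\times\GL_j)$.

\medskip\noindent(ii) $\varrho=0$. For the Klein bottle,
$$
\mathbb W_0=\frac{z(z-w)}{z^2-1}\,(2T+z^2T^2+2T^3)+O(T^4).
$$
This deforms the series $2T+qT^2+2T^3+\cdots$ of \cite[\S1.1]{LRV}.

\medskip\noindent(iii) $\varrho=1$. Formula \eqref{rank2} gives
$$
{\rm H}_c(\cM_{1,2};q,t)=\frac{(qt^2+t)^2}{qt^2-1}
\left(qt^2\left(\frac{2(q^2t^4+t)^2}{q^2t^4-1}+\frac{(qt^2+t)^2}{qt^2-1}+q^2t^4+t^2\right)+2t^3\right).
$$
At $t=-1$ this is the point count $3q^4-2q^3-3q^2+2$.

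\begin{remark}
(i) The $E$-series is the specialization $zw=1$. There the term $\Log\Omega_0$ disappears, and the factor in front of $\Log\tilde\Omega$ becomes $q-2-\epsilon$, the $E$-polynomial of $\Gm\setminus\{\pm1\}$ with its inversion. The two surviving terms correspond to the fixed and the free orbits of inversion in \cite[\S3.4]{LRV}.

(ii) The formula does not depend on the characteristic. By spreading out, one cohomological degree at a time, it also holds over $\mathbb C$ for Deligne's weight filtration.

(iii) As far as we know, individual cohomology groups had been computed only for related spaces. These include the ${\rm SU}(2)$ representation spaces \cite{Ba,Vo} and some twisted punctured stacks with $r\leq2$ \cite{LRV,Sc}. For the latter, Scognamiglio \cite{Sc} showed that the obvious two-variable deformation of the $E$-series is wrong.

(iv) At $\epsilon=1$, $\tilde\Omega$ is the series in the conjecture of Hausel and Rodriguez-Villegas \cite{HRV} for the orientation cover $\tilde\Sigma$. We do not assume that conjecture. What we need about $\tilde\Sigma$ is proved together with the statements for $\Sigma$.
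\end{remark}

\begin{remark}
The proof punctures $\Sigma$ and lets the eigenvalues of the monodromy vary. This gives a complex on a torus, and we want its stalk at $1$. In \S\ref{mass} we compute its Mellin transform, and in \S\S\ref{charvar}--\ref{cover} we recover the stalk.

Several ideas are borrowed. Character sheaves were related to the homology of character stacks in \cite{BGN}, and to Hilbert schemes by Ho and Li \cite{HL2}, following \cite{GNR}. The series of \cite{HRV} was interpreted on Hilbert schemes in \cite{CDP,CRV}. The residue objects of \S\ref{residue} are as in \cite{DS}. The decomposition in \S\ref{decomp} is a version with flags of the one in \cite{MR,DM}.
\end{remark}

\section{Preliminaries}

\subsection{Log and Exp}

Put $\Lambda=\overline{\mathbb Q}_\ell$ and $s=zw$, and fix a half Tate twist. Vector spaces are graded by a degree $i$ and a weight $m$. The \emph{class} of $V$ is
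$$
[V]=\sum(-1)^i\dim V^{i,m}\,z^iw^{i-m}.
$$
Thus $[H_c^*(\fX)]={\rm H}_c(\fX;w^{-2},-zw)$. The shift $[1]$ multiplies classes by $-1/s$, and $[1](\frac12)$ multiplies them by $-1/z$. If an involution $\tau$ acts, with eigenspaces $V^\pm$, we put $[V]=[V^+]+\epsilon[V^-]$.

Let $\psi_j$ raise $z,w,\epsilon,T$ to the $j$-th power. Then $\Exp f=\exp\sum_j\psi_j(f)/j$, and $\Log$ is its inverse. The symmetric algebra on $V$, formed with the Koszul sign rule, has class $\Exp[V]$.

A \emph{shift} may change both gradings, and $\Hom$ denotes the sum over all shifts. Thick subcategories are closed under shifts.

\subsection{Mellin transform}

Let $\bT=\Gm^n$. Complexes on $\bT$ are mixed and bounded above. Their \emph{constituents} are the geometrically simple subquotients of their perverse cohomology sheaves. A character $\theta=(\theta_1,\dots,\theta_n)$ of the tame fundamental group defines a rank one local system $\cL_\theta$. The \emph{spectrum} of $\cF$ is the set of $\theta$ with $H_c^*(\bT,\cF\otimes\cL_\theta)\neq0$. We use two consequences of theorems of Gabber and Loeser \cite[3.4.1, 5.1.1]{GL}.

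\begin{itemize}
\item[(GL1)] The spectrum of a complex is the union of the spectra of its constituents.
\item[(GL2)] A simple perverse sheaf is, up to shift, the product of some $\cL_\theta$ with the pull-back of a perverse sheaf of non-zero Euler characteristic on $\bT/\bT'$, for a subtorus $\bT'$. Its spectrum is therefore a coset of the group of characters coming from $\bT/\bT'$.
\end{itemize}

Let $y_1,\dots,y_n$ be the logarithms of monodromy. They have degree $0$ and weight $-2$. Let $\cU_j$ be the unipotent local system with stalk $\Lambda[y]/(y)^j$, and put
$$
N(\cF)=\varprojlim_jH_c^*(\bT,\cF\otimes\cU_j).
$$
We identify this with the bigraded $\Lambda[y]$-module of its Frobenius-finite vectors, of which it is the completion. We have $N(\cL_\theta)=0$ for $\theta\neq1$. For a subtorus $\bT'$ of dimension $d$, with logarithms of monodromy $y'$, we have
\begin{equation}\label{subtorus}
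N(\Lambda_{\bT'})=\big(\Lambda[y]/(y')\big)[-2d](-d).
\end{equation}

\subsection{The complexes $\cF_n$ and $\tilde\cF_n$}

We treat two cases together.

(I) $G=G^\natural=\GL_n$ and $\tau=1$.

(II) $n=2k$, $G=\GL_k\times\GL_k\subset\GL_n$ and $G^\natural=G\tau$, where $\tau$ is the permutation matrix exchanging $i$ and $i+k$ for all $i\leq k$.

\noindent
Case (II) describes local systems of rank $k$ on $\tilde\Sigma$. There $\tau$ acts on everything by conjugation, and $\epsilon$ records this action.

Let $\bT\subset B\subset G$ be the diagonal and upper triangular subgroups, and let $W$ be the Weyl group of $G$. Define $h:(G^\natural)^r\to G$ by $h(g)=g_1^2\cdots g_r^2$. Let $\pi:\fX=[h^{-1}(B)/B]\to\bT$ be the diagonal part of $h$. The direct image of $\Lambda$ under $G\times^BB\to G\times\bT$ is a shifted simple perverse sheaf, and it is $W$-equivariant by Springer theory. So $\pi_!\Lambda$ is $W$-equivariant. Put
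$$
\cF=\pi_!\Lambda[e](e/2)\otimes\sgn,\qquad e=(r-1)\dim G-n .
$$
We write $\cF_n$ in case (I), and $\tilde\cF_n$ in case (II), where $\tau$ acts trivially on $\sgn$. The sign component of the Springer sheaf is a skyscraper at $1$ in degree $2\dim G/B$. Hence
\begin{equation}\label{stalk}
[(\cF_n)_1^W]=(-z)^{-\varrho n^2}[H_c^*(\cM_{\varrho,n})].
\end{equation}
The Chern classes $x_1,\dots,x_n\in H^2({\rm B}B)$, of degree $2$ and weight $2$, act on $\cF$. Put $A=\Lambda[x,y]\rtimes W$ and $\bar A=A/(y)$.

\subsection{Hilbert schemes}\label{hilb}

In case (I), let $X$ be the Hilbert scheme of $n$ points in the plane over $\Lambda$. In case (II), let $X$ be the square of the Hilbert scheme of $k$ points. A partition then means a pair of partitions of $k$. Partitions are ordered by dominance, componentwise for pairs.

The torus $\mathbb T$ with characters $z,w$ acts on $X$, the coordinates $x,y$ having characters $z^2,w^2$. The fixed points are the partitions, with rows in the $x$-direction. Each box of $\lambda$ gives two characters of the cotangent space at $\lambda$:
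$$
z^{2a+2}w^{-2l}\quad\text{(first kind)},\qquad z^{-2a}w^{2l+2}\quad\text{(second kind)}.
$$
The product of all of them is $s^{2n}$. Every non-empty closed $\mathbb T$-stable subset contains a fixed point. If it is projective and contains only one, it equals that point.

Let $Z\subset X$ be the locus of subschemes supported on the $x$-axis. It is paved by the cells $Z_\lambda$ on which $y$ has Jordan type $\lambda'$ (see \cite[Ch.~7]{Na}). The cell $Z_\lambda$ is a linear representation of $\mathbb T$ whose coordinates have the characters of the first kind. The positions of the $\lambda_1$ columns define its Bia\l ynicki-Birula projection $Z_\lambda\to\mathbb A^{\lambda_1}$.

By Haiman's theorems \cite{H1,H2} and \cite{BKR}, the Procesi bundle $\cP$ on $X$ is a tilting generator with endomorphism algebra $A$. Moreover $\cP^W=\cO$, $\cP^{\sgn}=\cO(1)$ and $\cP^\vee\cong\cP(-1)\otimes\sgn$. The fibre of $\cO(1)$ at $\lambda$ has class $d_\lambda=\prod z^{2a}w^{2l}$.

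Since $Z$ has codimension $n$, the $y_i$ form a regular sequence on $\cP$, and $\cP/y\cP$ is Cohen--Macaulay. At a general point of $Z_\lambda$ its fibre is the permutation representation of $W$ on $W/W_{\lambda'}$. By Young's rule its $\mu$-isotypic part has support $\bigcup_{\lambda'\leq\mu}Z_\lambda$. Exchanging $x$ and $y$ as well, we get
\begin{equation}\label{triang}
\lambda\in{\rm supp}\,(\cP/y\cP)_{\mu'}\iff\lambda\geq\mu,\qquad
\lambda\in{\rm supp}\,(\cP/x\cP)_{\mu}\iff\lambda\leq\mu .
\end{equation}

On $\mathbb T$-stable open sets, $\cO$ is a sheaf of bigraded algebras in even degrees. By a \emph{complex on $X$} we mean a quasi-coherent weight-graded dg-module over this sheaf. Its total cohomology is a $\mathbb T$-equivariant quasi-coherent sheaf. Let $A$ act on $\cP$ from the right, with $v\in W$ acting by $\sgn(v)v^{-1}$. The tilting property is expressed by quasi-isomorphisms of bounded equivariant complexes, and these survive totalization. So $M\mapsto\cP\otimes^L_AM$ is an equivalence from weight-graded dg $A$-modules to complexes on $X$.

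\subsection{Character sheaves}

Let $\cD$ be the category of constructible graded sheaves on the adjoint quotient $[G/G]$, in the sense of \cite{HL1}. Graded sheaves form stable $\infty$-categories with six operations and a perverse $t$-structure. They receive a functor from mixed complexes, and their $\Hom$ spaces are the geometric Ext groups graded by weight. Write $D$ for Verdier duality and $\delta$ for the skyscraper at $1$.

Let $\Ind$ be parabolic induction from $\bT$. Put $\bS=\Ind\Lambda=\bigoplus_\mu\bS_\mu\otimes V_\mu$, where the $V_\mu$ are the irreducible representations of $W$ and the trivial one corresponds to the constant sheaf. Let $\cC\subset\cD$ be the thick subcategory generated by $\bS$.

Ho and Li \cite{HL2} prove that \emph{the weight-graded dg-algebra of endomorphisms of $\bS$ is formal, with cohomology $H^*([\bT/\bT])\rtimes W$.} By the Koszul resolution this is also the dg-algebra of endomorphisms of the $A$-module $\bar A$. So $\cC$ is equivalent to the category of perfect dg $A$-modules with $(y)$-power torsion cohomology, and $\bS$ corresponds to $\bar A$. By \S\ref{hilb} we obtain an equivalence $C\mapsto\tilde C$ from $\cC$ to the perfect complexes on $X$ supported on $Z$. It sends $\bS_\mu$ to $(\cP/y\cP)_{\mu'}$. In case (II) we take the tensor square of the equivalence for $\GL_k$, which is compatible with $\tau$.

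The ind-object $\bJ=\varinjlim\Ind\cU_j^\vee$ carries operators $x_i$, $y_i$ and $W$. By duality, $N(\pi_!\Lambda)$ is the graded dual of $\Hom(h_!\Lambda,\bJ)$.

\begin{lemma}\label{dict}
The equivalence can be chosen so that the following hold, up to fixed shifts and naturally in $C\in\cC$.

(i) $\tilde\bJ=R\Gamma_Z\cP$, compatibly with $x$, $y$ and the usual action of $W$ on $\cP$.

(ii) $\Hom(\delta,C)=\Hom(\cO,\tilde C)$ and $\Hom(\delta,DC)=\Hom(\tilde C,\cO(1))$.

(iii) For each $F\in\cD$ there is a perfect complex $\cE_F$ on $X$ with $\Hom(F,C)=\Hom(\cE_F,\tilde C)$.
\end{lemma}

\begin{proof}
(i) By d\'evissage from $\cV=\Lambda$, we have $\Hom(\bS,\Ind\cV)=H^*([\bT/\bT],\cV)\otimes\Lambda[W]$ for unipotent $\cV$. So $\Hom(\bS,\bJ)=\bar A$, which lies in even degrees. The local cohomology module $H^n_{(y)}(A)$ is built from its submodule $\bar A$ by adding weight shifts of summands of $\bar A$. The obstructions to extending $\bS\to\bJ$ to it have odd degree, so they vanish. The extension is an isomorphism, because it is one after applying $\Hom(\bS,-)$.

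The endomorphism algebra of this module is $A$, acting from the right. The operators $x_i$ and $W$ on $\bJ$ are determined by their bidegrees and their restrictions to $\bS$. Since $W$ acts on $1/(y_1\cdots y_n)$ by the sign, they become the usual operators on $\cP$. The operators $y_i$ on $\bJ$ commute with the $x_j$, so by their bidegree they are linear forms in $y\in A$. These forms are independent and are permuted by $W$. We absorb this linear substitution into the equivalence.

(ii) Both functors send $\bS$ to a shift of $H^*({\rm B}G)\otimes H_*(G/B)$. This is free of rank one over $\Lambda[x]$, on a generator that transforms by $\sgn$. By the same parity argument, the generator lifts to an isomorphism of the first functor with the sign component of the $A$-module, and of the second with $\Hom(-,\bJ^{\sgn})$.

(iii) Consider the right dg $A$-module $M=\varprojlim R\Hom(F,A/(y)^j)$. Then $M\otimes_A^L-$ and $R\Hom(F,-)$ agree on $\bar A$, hence on $\cC$. As $\Hom(F,\bS)$ is finitely generated over $H^*({\rm B}G)$, the $y$-adic spectral sequence shows that $M$ has finitely generated cohomology. Since $A$ has finite global dimension, $M$ is perfect. Take for $\cE_F$ the complex corresponding to its dual.
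\end{proof}

We shift the equivalence so that $\cE_\delta=\cO$.

\section{Mass formula}\label{mass}

We say that a $\Lambda[x]$-module has \emph{depth} at least $j$ if its local cohomology at the ideal $(x)$ vanishes below degree $j$. This section proves the following.

\begin{theorem}[Mass formula]\label{massthm}
(i) We have
$$
\sum_nz^{-2n}[N(\cF_n)^W]\,T^n=\Omega,\qquad
\sum_{n\text{ even}}z^{-2n}[N(\tilde\cF_n)^W]\,T^n=\tilde\Omega .
$$

(ii) For $n\geq1$ there is a decomposition of $A$-modules $N(\cF_n)=\bigoplus_{m\equiv n\,(2)}N_m$, in which $N_m$ contributes the terms of $\Omega$ with $o(\lambda)=m$. The element $y_1\cdots y_n$ is injective on $N_0$ and zero on the other $N_m$. The graded dual of $N_m$ has depth at least $\max(m,1)$.
\end{theorem}

\subsection{Convolution ideals}

Let $p:[G^2/G]\to[G/G]^2$ be the projection and $\mathsf m:[G^2/G]\to[G/G]$ the product. The convolution $F*F'=\mathsf m_!p^*(F\boxtimes F')$ makes $\cD$ braided monoidal, with unit $\delta$. The right adjoint of $F*-$ is $D({\rm inv}^*F*D-)$. Write $F_r=h_!\Lambda$, so that $F_r=F_1^{*r}$. In this section we allow $r=0$.

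Let $\cI_\lambda\subset\cC$ consist of the objects whose complex on $X$ is supported at the point $\lambda$.

\begin{lemma}\label{ideal}
For every $F\in\cD$, the category $\cI_\lambda$ is stable under $F*-$ and under its right adjoint. It is also stable under $D$.
\end{lemma}

\begin{proof}
Let $\cC_{\geq\mu}$ be generated by the $\bS_\nu$ with $\nu\geq\mu$. It is also generated by the sheaf $\Ind_P\Lambda$ induced from the constant sheaf on a parabolic subgroup $P$ of type $\mu$. Now $F*\Ind_P\Lambda$ is obtained from the $P$-biequivariant complex $F*\Lambda_P$ by pushing forward along $[G/_{\rm ad}P]\to[G/G]$. It is therefore built from summands of the complexes obtained in the same way from $B$ and the intersection complexes of $\overline{BvB}$, with $v$ maximal in its $W_P$-double coset.

By Lusztig \cite{Lu} (see also \cite[\S2.4]{AN}), such a complex is a sum of shifts of the $\bS_\nu$. The graded multiplicity of $\bS_\nu$ is the trace of the Kazhdan--Lusztig element $C'_v$ on the Hecke module $\nu$. This trace vanishes unless $V_\nu^{W_P}\neq0$, that is, unless $\nu\geq\mu$. So $\cC_{\geq\mu}$ is stable under convolution. It is stable under $D$, hence also under the right adjoints.

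We claim that $C\in\cC$ lies in $\cI_\lambda$ if and only if
\begin{center}
$C\in\cC_{\geq\lambda}$,\quad $\Hom(\bS_\mu,C)=0$ for $\mu>\lambda$,\quad and $H^{>0}({\rm B}G)$ acts nilpotently on $C$.
\end{center}
The last condition says that $\Hom(\bS,C)$ is finite-dimensional, or equivalently that $\tilde C$ is supported on the punctual Hilbert scheme. On $A$-modules, the functor $\Lambda\otimes^L_{\Lambda[x]}-$ sends each $\bS_\mu$ to $V_\mu$ in one fixed degree, so it counts constituents. Hence the multiplicity of $\bS_\mu$ in $C$ is $\dim\Hom((\cP/x\cP)_\mu,\tilde C)$. By \eqref{triang}, objects of $\cI_\lambda$ satisfy the three conditions.

Conversely, the conditions force every fixed point $\nu$ of ${\rm supp}\,\tilde C$ to satisfy $\nu\geq\lambda$. Take $\nu$ maximal. The supports of $\tilde\bS_\nu$ and $\tilde C$ meet in a projective set with one fixed point, hence exactly in $\nu$. So $\Hom(\bS_\nu,C)\neq0$ and $\nu=\lambda$. This proves the claim.

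The right adjoints preserve the three conditions. For $C\in\cI_\lambda$ we also have $\Hom(C,\bS_\mu)=0$ for $\mu>\lambda$, so $DC\in\cI_\lambda$. Stability under convolution follows by duality.
\end{proof}

\subsection{Residue objects}\label{residue}

Fix $\lambda$. For $F\in\cD$, let $\hat F$ be the pro-object of $\cI_\lambda$ which corepresents $R\Hom(F,-)$ on $\cI_\lambda$. Lemma \ref{ideal} and adjunction give $\hat F=F*\hat\delta$. So $\one=\hat\delta$ is a unit for pro-objects of $\cI_\lambda$, and $F\mapsto\hat F$ is monoidal.

By Lemma \ref{dict}, $\hat F$ is the completion of $\cE_F$ at $\lambda$. In particular $R=\Hom(\one,\one)$ is the graded completion of $\cO$ at $\lambda$. It is a regular graded-local ring in even degrees, with homogeneous parameters $t_1,\dots,t_{2n}$. We use the same letter for a parameter and its character. We work in the thick subcategory generated by $\one$, and put $H(Y)=\Hom(\one,Y)$. This subcategory contains every $\hat F$, and $H(\hat F)$ is the completed cohomology sheaf of $\cE_F$. Its objects with $\dim H(Y)<\infty$ form $\cI_\lambda$.

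Write $\Kos(t)$ for the cone of a parameter $t$ on $\one$, and $\Kos(t,t',\dots)$ for the convolution of such cones. Even endomorphisms of $\Kos(t)$ embed in $H(\Kos(t))=R/t$, so $t$ acts on $\Kos(t)$ by zero. Hence $\Kos(t)\to\Kos(t)*\Kos(t)$ splits. The object
$$
\bk=\Kos(t_1,\dots,t_{2n})\in\cI_\lambda
$$
therefore has $H(\bk)=\Lambda$, and it has a product $\bk*\bk\to\bk$ with $1\cdot1=1$. The product induces maps
\begin{equation}\label{kunneth}
\Hom(Y,\bk)\otimes\Hom(Y',\bk)\to\Hom(Y*Y',\bk),\qquad H(Y*\bk)\to\Hom(Y,\bk)^\vee .
\end{equation}
They are isomorphisms for $Y=Y'=\one$, hence for all $Y,Y'$.

\begin{lemma}\label{klein}
Forgetting the action of $\tau$, we have $\Hom(F_1,\bk)^{\otimes2}\cong\Hom(D\tau^*\bk,\bk)$.
\end{lemma}

\begin{proof}
The product is adjoint to a map $\bk\boxtimes\bk\to p_*\mathsf m^!\bk$. By \eqref{kunneth} this becomes an isomorphism under $\Hom(F\boxtimes F',-)$ for all $F,F'\in\cD$. Taking direct images of points for $F,F'$, we see that it is an isomorphism.

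Substitute $g_1=ub$ and $g_2=b^{-1}$, with $u\in G$ and $b\in G^\natural$. Then $g_1^2g_2^2=u\cdot bub^{-1}$. So $F_2=\mathsf m_!p^*\Delta_!\Lambda$, where $\Delta:[G/G]\to[G/G]^2$ is the graph of $\tau$. Thus
$$
\Hom(F_1,\bk)^{\otimes2}=\Hom(F_2,\bk)=\Hom(\Delta_!\Lambda,\bk\boxtimes\bk)=\Hom(D\tau^*\bk,\bk).\qedhere
$$
\end{proof}

\subsection{Case $r=1$: the crosscap}

Let $\iota$ be the involution of $X$ given by $(x,y)\mapsto(x,-y)$ followed by $\tau$, and let $L=X^\iota$. It is smooth of dimension $n$. At a fixed point $\lambda\in L$, choose parameters $f_1,\dots,f_n$ that are odd under $\iota$ and $u_1,\dots,u_n$ that are even.

In case (I), a box with even leg gives a $u_i$ of the first kind and an $f_i$ of the second kind. A box with odd leg does the opposite. In case (II), $L$ is connected and its fixed points are the pairs $(\lambda,\lambda)$, which we denote by $\lambda$. A box of $\lambda$ gives two $u_i$, with characters $z^{2a+2}(\epsilon w^2)^{-l}$ and $z^{-2a}(\epsilon w^2)^{l+1}$. The $f_i$ have the characters $\epsilon u_i$.

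\begin{proposition}\label{crosscap}
For $r\geq1$ the cohomology sheaf of $\cE_{F_r}$ is a vector bundle on $L$. Its fibre at $\lambda$ has class $c_\lambda^r\prod_i(1-f_i/s)^{r-1}$, where
$$
c_\lambda=\kappa\prod_{l\text{ even}}z^{2a+1}\prod_{l\text{ odd}}(-w^{2l+1})\ \text{ in case (I)},\qquad
c_\lambda=\kappa\prod(-\epsilon^lz^{2a+1}w^{2l+1})\ \text{ in case (II)},
$$
and $\kappa$ is a signed monomial independent of $\lambda$ and $r$.
\end{proposition}

\begin{proof}
The locus where the first assertion fails is closed and $\mathbb T$-stable. So it suffices to study $Y=\hat F_1$ at each fixed point. At a fixed point outside $L$, the objects $\bk$ and $D\tau^*\bk$ have disjoint supports. Then $H(Y*\bk)=0$ by Lemma \ref{klein}, and $Y=0$ by Nakayama's lemma. Now let $\lambda\in L$.

\emph{The $f_i$ act on $Y$ by zero.} The automorphism $(g,u)\mapsto(g^2ug^{-1},gu^{-1}g^{-1})$ of $G^\natural\times G$ preserves $g^2u$. It gives a natural isomorphism $F_1*F\cong F_1*\iota^*F$, where $\iota$ acts on $[G/G]$ by inversion followed by $\tau$. On $\bJ$ this involution sends $x_i$ to $x_{\tau i}$ and $y_i$ to $-y_{\tau i}$. The ring $\Lambda[x,y]^W$ of endomorphisms of the functor $\Hom(\delta,-)$ on $\cC$ acts faithfully on $\Hom(\delta,\bJ)$. So $\iota^*$ acts on this ring as the involution $\iota$ of $X$ does. The same then holds on $R$, because the Hilbert--Chow map is birational. Apply the natural isomorphism to $F=\one$. Since $R$ acts centrally, $f$ and $\iota(f)$ act equally on $Y$ for all $f\in R$. So $2f_i$ acts by zero.

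\emph{$Y$ is a Koszul object.} It follows that $Y*\bk$ is a sum of $2^n$ shifts of $Y*\Kos(u)$. By Lemma \ref{klein} and \eqref{kunneth},
\begin{equation}\label{square}
H(Y*\bk)^{\otimes2}\cong H(D\tau^*\bk*\bk).
\end{equation}
By Lemma \ref{dict}(ii) and local duality, $H(D\tau^*\bk)$ is a line, whose class is $d_\lambda$ times a factor independent of $\lambda$. The right side of \eqref{square} is obtained from this line by $2n$ successive cones, so its dimension is at most $2^{2n}$. It is not zero, because at $s=1$ its class is a monomial times $\prod(1-t_i)\neq0$. Hence $H(Y*\Kos(u))$ is a line, and the bound $2^{2n}$ is attained.

If $H(Y'*\Kos(t))$ lies in degrees of one parity, then by Nakayama's lemma so does $H(Y')$, and $t$ is injective on it. Thus $u_1,\dots,u_n$ is a regular sequence on $H(Y)$ with one-dimensional quotient. So $H(Y)$ is a shift of $R/(f)$. Let $c_\lambda$ be the class of its generator. The generator extends to a map $\Kos(f)\to Y*\Kos(f)\to Y$, which is an isomorphism up to this shift. Therefore $Y^{*r}$ is a direct sum of shifts of $Y$, with the stated class. In case (II) this step is carried out with $\tau$-equivariant objects, averaging the maps over $\tau$.

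\emph{The value of $c_\lambda$.} Since the bound is attained, \eqref{square} shows that at $\epsilon=1$ the class $c_\lambda^2\prod(1-f_i/s)^2$ is a constant times $d_\lambda\prod(1-t_i/s)$. The latter is a constant times $\prod(z^{2a+1}-w^{2l+1})^2$, taken over all $n$ boxes. This gives $c_\lambda$ up to sign, and the sign of the class of a line is fixed by its degree.

In case (II), $\iota$ is the product of $\tau$ and the element $(z,w)=(1,\sqrt{-1})$ of $\mathbb T$. This product acts by a constant on an equivariant line bundle over the connected variety $L$. That determines the power of $\epsilon$ up to a constant.
\end{proof}

\subsection{Proof of Theorem \ref{massthm}}

By Lemma \ref{dict}, the dual of $N(\cF)$ is a shift of $H_Z(X,\cE_{F_r}^\vee\otimes\cP)$. The cohomology sheaf $\cH$ of $\cE_{F_r}$ is a vector bundle on a smooth subvariety $L'$ of codimension $c$. Here $(L',c)=(L,n)$ for $r\geq1$, and $(L',c)=(X,0)$ for $r=0$. So the cohomology sheaf of $\cE_{F_r}^\vee$ is $\cH^\vee\otimes\det N_{L'/X}[-c]$.

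The cell $Z_\lambda\cap L'$ is an affine space. Its codimension $j$ in $L'$ is the number of cotangent characters of $L'$ of the second kind. For $r=0$ we have $j=n$, and in case (II) with $r\geq1$ we have $j=k$. In case (I), $L$ is the disjoint union of the open and closed sets $L_m$ on which $\iota$ has trace $m$ on the tautological bundle. We have $\lambda\in L_{o(\lambda)}$, and $j=(n-m)/2$ on $L_m$.

On each of these pieces, the local cohomology of a vector bundle along $Z$ therefore lies in the single degree $j$, and it is filtered by the contributions of the cells. So the spectral sequence computing $H_Z$ from the cohomology sheaf degenerates. Adding up the cells and dualizing, we get
\begin{equation}\label{cells}
[N(\cF)]=\gamma\sum_\lambda[\cH_\lambda]\,[\cP_\lambda^\vee]\,(-s)^{n-c-j}
\prod_{\text{first kind}}\frac1{u-1}\prod_{\text{second kind}}\frac1{1-u}.
\end{equation}
Here $u$ runs over the cotangent characters of $L'$, and $\gamma$ is $(-z)^{-e}$ times a signed monomial independent of $r$. Because of the twist by $\sgn$ in $\cF$, taking $W$-invariants replaces $[\cP_\lambda^\vee]=[\cP_\lambda]/d_\lambda$ by $1/d_\lambda$.

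Insert Proposition \ref{crosscap}. In case (I) with $r\geq1$ we get $[N(\cF)]=\gamma_0\gamma_1^r\sum\omega_\lambda[\cP_\lambda]$, for signed monomials $\gamma_0,\gamma_1$ independent of $r$. In case (II) we get the same with $\tilde\omega_\lambda$. For $r=0$ and $\epsilon=1$ we get
$$
[N(\cF)]=\gamma_0\sum_\lambda\frac{[\cP_\lambda]}{\prod(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}.
$$

To find the constants, take the part of top degree and, within it, of top weight. In $N(\cF)$ this part has monomial $(-z)^{-e}z^{2\dim\fX}$. It has a basis indexed by the components of $\fX$ of top dimension, and $\tau$ permutes this basis. For $r=0$ we have $\fX={\rm B}B$, so the monomial is $1$, while the formula gives $\gamma_0z^{-2n}$. For $r=1$, every non-empty Bruhat stratum of $\fX$ is a coset of $B\cap vBv^{-1}$ modulo that group. So $\dim\fX=0$ and the monomial is $(-z)^n$, while the formula gives $\gamma_0\gamma_1(-z)^{-n}$. Hence $\gamma_0=z^{2n}$ and $\gamma_1=1$, up to powers of $\epsilon$.

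In case (II) with $r=2,3$, the top part comes from $\lambda=(k)$ alone and is one-dimensional. So $\tau$ fixes it, and both powers of $\epsilon$ are trivial. This proves (i).

For (ii), let $N_m$ be the contribution of $L_m$. On $X$ the function $y_1\cdots y_n$ is the determinant of $y$ on the tautological bundle. On $L$ the operator $y$ anticommutes with $\iota$, so this determinant vanishes on $L_m$ for $m>0$. On $L_0$, the set $Z$ is cut out by the $j=n/2$ elementary symmetric functions $e_2(y),e_4(y),\dots,e_n(y)$. So $e_n(y)$ is surjective on $H^j_Z$, and hence injective on $N_0$.

Finally, the contribution of a cell to the dual of $N_m$ is an increasing union of iterated extensions of vector bundles on $Z_\lambda\cap L$. The locus $x=0$ has codimension $\lambda_1\geq\max(o(\lambda),1)$ in this cell. This gives the bound on the depth.\qed

\section{Character varieties of non-orientable surfaces}\label{charvar}

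\subsection{Decomposition over set partitions}\label{decomp}

A \emph{block} is a non-empty subset $I\subset\{1,\dots,n\}$. In case (II) we require it to meet the two halves equally. Our constructions in rank $|I|$ can be indexed by $I$.

\begin{proposition}\label{sym}
There are $W$-equivariant complexes $\cB_n$ on $\bT$, each the product of a bounded complex with $H_c^*({\rm B}\Gm)$, such that
$$
\cF_n\cong\bigoplus_\fp\ \boxtimes_{I\in\fp}\,\cB_I .
$$
Here $\fp$ runs over the partitions of $\{1,\dots,n\}$ into blocks, and $W$ permutes the factors with the Koszul sign rule. The same holds $\tau$-equivariantly for $\tilde\cF_n$, with complexes $\tilde\cB_n$.
\end{proposition}

The isomorphism is over $K$. It splits a Frobenius-stable filtration whose graded object is the right side, so it can be used to compute weights.

\begin{proof}
Let $U=(G^\natural)^r$, and let $\mathfrak g,\mathfrak b,\ft$ be the Lie algebras. Consider
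$$
\rho:[(U\times\mathfrak b)/B]\to Y_n=\big((U\times\mathfrak g)/\!/G\big)\times_{\ft/W}\ft,\qquad
\cG=\rho_!\Lambda[r\dim G](\tfrac r2\dim G).
$$
Springer theory makes $\cG$ equivariant.

\emph{Purity.} As in \cite{MR,DM}, add $j$ vectors which generate the representation. The resulting variety is smooth over $\ft$ and projective over $Y_n$. It is open in a vector bundle over our stack, and the codimension of its complement in each fibre tends to infinity with $j$. So every perverse truncation of $\cG$ is, up to shift, a truncation of the direct image of $\Lambda$ from such a variety. Hence $\cG$ is pure, and over $K$ it is a sum of shifted simple perverse sheaves \cite{BBD}. These are locally acyclic over $\ft$. So $\cG$ is determined by its restriction to the regular locus $\ft^{rs}$.

\emph{The regular locus.} Over $\ft^{rs}$, the map $\rho$ is the product of $\ft^{rs}$ with $\rho':[U/\bT]\to U/\!/\bT$. The strata of $U/\!/\bT$ are indexed by the $\fp$. The closed orbits over the stratum $\fp$ are the block diagonal tuples whose blocks have no invariant coordinate subspace. Their stabilizer is $\bT_\fp=\Gm^\fp$. By Luna's theorem, the transverse slice to $\rho'$ is $[E/\bT_\fp]\to E/\!/\bT_\fp$, where $E$ is the space of off-diagonal blocks. The character $x_I-x_J$ has multiplicity $m_{IJ}=r|I||J|$ in $E$ in case (I), and $m_{IJ}=r|I||J|/2$ in case (II).

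The summand of $\rho'_*\Lambda$ belonging to this stratum is the image of the costalk in the stalk on the slice. In other words, it is the image in $H^*({\rm B}\bT_\fp)$ of the equivariant Borel--Moore homology of the nullcone of $E$. The nullcone is a union of linear subspaces, one for each ordering of the blocks. The target is pure, so the image is generated by the classes of these subspaces. They all equal $\pm\prod_{I<J}(x_I-x_J)^{m_{IJ}}$. This class has degree $\dim E$. Exchanging two blocks of size $|I|$ multiplies it by $(-1)^{r|I|}$, which is the Koszul sign for our shifts.

The direct sum maps $\oplus:\prod Y_I\to Y_n$ are finite, so they commute with intermediate extension. Dualizing the above, we obtain
$$
\cG\cong\bigoplus_\fp\oplus_*\boxtimes_{I\in\fp}\Big({\rm IC}_{Y_I}\otimes H_c^*({\rm B}\Gm)[-1](-\tfrac12)\Big).
$$
This is canonical on perverse cohomology, and averaging makes the splitting equivariant.

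\emph{Fourier transform.} For $(g,\xi,\bar\xi)\in Y_n$ and $t\in\bT\subset\ft$, consider the function ${\rm tr}(\xi h(g))-{\rm tr}(\bar\xi t)$. It is additive under $\oplus$. Tensor $\cG$ with its Artin--Schreier sheaf and push forward to $\bT$ with compact supports. The right side becomes a sum of exterior products, which defines $\cB_I$. On the left side, integrating over $\xi\in\mathfrak b$ imposes that $h(g)\in B$ with diagonal $t$. So we get $\pi_!\Lambda[e](e/2)$. The Fourier transform twists the Springer action by $\sgn$ \cite{Br}, so the result is $\cF$.
\end{proof}

\subsection{The constituents of $\cB_n$}

For $0<k<n$ put $I=\{1,\dots,k\}$, $J=\{k+1,\dots,n\}$ and $V=K^I$. If $n=2k$, define substacks of the stack $\fX$ of case (I) by
$$
\fX'=\{g_i^2V=V\text{ for all }i\},\qquad
\fY=\fX'\cap\{g_iV\cap V=0\text{ for all }i\},\qquad
\fX^\circ=\fX\setminus(\fX'\setminus\fY).
$$
Thus $\fX^\circ$ is open in $\fX$, and $\fY$ is closed in $\fX^\circ$.

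\begin{lemma}\label{acyclic}
(i) If $\theta$ is in the spectrum of $\cF_n$, then $\theta^{-1}\in W\theta$.

(ii) There is a map $\cF_n\to\cF_I\boxtimes\cF_J$ commuting with the $x_i$. Every $\theta$ in the spectrum of its cone satisfies $\theta_i=\theta_j^{\pm1}$ for some $i\in I$, $j\in J$.

(iii) If $n=2k$, the inclusions $\fX\supset\fX^\circ\supset\fY$ give maps $\cF_n\leftarrow\cF^\circ\to\tilde\cF_n$. Every $\theta$ in the spectrum of either cone satisfies $\theta_i=\theta_j$ for some $i\in I$, $j\in J$, or $\theta_i\theta_{i'}=1$ for some $i,i'$ in the same half.
\end{lemma}

\begin{proof}
A point of $\fX$ is a tuple $g$ together with a flag $E_r$ fixed by $h(g)$. Put $E_i'=g_iE_i$ and $E_{i-1}=g_iE_i'$, so that $E_0=E_r$. Once the $E_i$ are fixed, $\pi^*\cL_\theta$ is an exterior product of local systems on the sets $\{g_i\mid g_i^2E_i=E_{i-1}\}$. We make two observations.

First, a maximal torus fixing $E_i$ and $E_{i-1}$ acts on the $i$-th set by conjugation. The local system transforms by $\theta/v\theta$, where $v$ is the relative position of these flags. So the cohomology vanishes unless $v\theta=\theta$.

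Second, fix $E_i'$ as well. The possible $g_i$, if there are any, form a torsor under the stabilizer of $(E_i,E_i')$. Since $(gb)^2=g^2(g^{-1}bg)b$, the local system transforms by $\theta\cdot v'\theta$, where $v'$ is the relative position of $E_i$ and $E_i'$. So the cohomology vanishes unless $v'\theta=\theta^{-1}$.

The second observation gives (i). If $\theta$ satisfies none of the relations in (ii), it also shows that only the closed substack $\{g_iV=V\text{ for all }i\}$ contributes. This substack maps to the product of the stacks for $I$ and $J$. The fibres are quotients of affine spaces by unipotent groups, of dimension $(r-1)|I||J|$. This proves (ii).

If $\theta$ satisfies none of the relations in (iii), the first observation removes $\fX\setminus\fX'$ and the second removes $\fX'\setminus\fY$. On $\fY$, each $g_i$ is uniquely of the form $ug'u^{-1}$, where $g'$ exchanges $K^I$ and $K^J$, and $u$ lies in the unipotent radical of the stabilizer of $V$. So $\fY$ maps to the stack of case (II) with fibres of the same type, of dimension $(r-1)k^2$. In both (ii) and (iii) the shifts are absorbed by $e$.
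\end{proof}

For an unordered partition $\alpha=\{I,J\}$ into two sets of equal size, put $\chi_\alpha(t)=\prod_It_i/\prod_Jt_j$ and $\bT_\alpha=\ker\chi_\alpha$. Let $\Theta_\alpha$ be the group of characters $\theta$ pulled back along $\chi_\alpha$. The complex $\tilde\cF_n$ is supported on $\bT_\alpha$ for the standard $\alpha$.

Call a simple perverse sheaf \emph{$\alpha$-negligible} if its spectrum contains no coset of $\Theta_\alpha$. In the notation of (GL2), this means that $\chi_\alpha$ is non-trivial on $\bT'$. Such a sheaf is not supported in $\bT_\alpha$, and it is lisse or zero near the generic point of $\bT_\alpha$. A complex is $\alpha$-negligible if its constituents are. By (GL1), both cones in Lemma \ref{acyclic}(iii) are $\alpha$-negligible.

Let $\cL_-$ be the quadratic Kummer sheaf of the determinant. Since $\det h$ is a square, $\cF_n\otimes\cL_-\cong\cF_n$ equivariantly. By induction on $n$ and cancellation, the same holds for the perverse cohomology of $\cB_n$.

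\begin{proposition}\label{const}
Each constituent of $\cB_n$ is $\Lambda_\bT[n]$, $\cL_-[n]$ or some $\Lambda_{\bT_\alpha}[n-1]$. Each constituent of $\tilde\cB_n$ is $\Lambda_{\bT_\alpha}[n-1]$ for the standard $\alpha$.
\end{proposition}

\begin{proof}
We use induction on $n$. Suppose that the $\theta_i$ are not all equal up to inversion. After a permutation, Lemma \ref{acyclic}(ii) identifies the cohomology of $\cF_n\otimes\cL_\theta$ with that of $(\cF_I\boxtimes\cF_J)\otimes\cL_\theta$ for some $I,J$. In Proposition \ref{sym}, the partitions refining $\{I,J\}$ already account for all of it. So $\theta$ is not in the spectrum of $\cB_n$. By Lemma \ref{acyclic}(i), this spectrum lies in the union of the $\Theta_\alpha$ and the two characters of $\Lambda$ and $\cL_-$.

By (GL2), a constituent $P$ of $\cB_n$ other than $\Lambda[n]$ and $\cL_-[n]$ is then pulled back along some $\chi_\alpha$, which we may take to be standard. Its spectrum contains an element of $\Theta_\alpha$ whose square is not $1$. By Lemma \ref{acyclic}(iii), $P$ occurs in neither cone. So it occurs in $\tilde\cF_n$ and is supported on $\bT_\alpha$. Hence $P=\Lambda_{\bT_\alpha}[n-1]$.

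The constituents of $\tilde\cF_n$, with their degrees and multiplicities, are those of $\cF_n$ that are not $\alpha$-negligible. By induction, the partitions with more than one block contribute equally to the two lists. This gives the assertion for $\tilde\cB_n$.
\end{proof}

Let $N^t\subset N$ be the $(y)$-power torsion, and let $N^f$ be the quotient of $N$ by its $y_1\cdots y_n$-power torsion. Let $P$ be a perverse cohomology sheaf of $\cB_n$. By Proposition \ref{const} and \eqref{subtorus}, $N(P)$ lies in degrees $n-1$ and $n$. Every $y_i$ is injective on $N^{n-1}(P)$, and $N^n(P)$ has finite length. So the perverse spectral sequence for $N(\cB_n)$ degenerates, and
\begin{equation}\label{tf}
0\to N^t(\cB_n)\to N(\cB_n)\to N^f(\cB_n)\to0
\end{equation}
is exact. Its outer terms are the sums of the $N^n(P)$ and of the $N^{n-1}(P)$. By the K\"unneth formula,
\begin{equation}\label{tfsym}
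N^t(\cF_n)\cong\bigoplus_\fp\bigotimes_{I\in\fp}N^t(\cB_I),\qquad
N^f(\cF_n)\cong\bigoplus_\fp\bigotimes_{I\in\fp}N^f(\cB_I).
\end{equation}
For the same reason, the edge map $\bigoplus_iN^n(\pH^i\cF_n)\to N^t(\cF_n)$ is an isomorphism. It is natural, so it commutes with the $x_i$. By Theorem \ref{massthm}(ii), $N^f(\cF_n)=N_0$.

\subsection{The order of the constituents}

The stalks of the constituents could cancel in the stalk of $\cB_n$. We now show that they do not.

\begin{lemma}\label{depth}
For even $n\geq2$, the graded dual of $N^t(\cF_n)$ has depth at least $2$.
\end{lemma}

\begin{proof}
For $J\subset\{1,\dots,n\}$ with complement $I$, take the elements of $N(\cF_n)$ killed by a power of each $y_i$, $i\in I$. Let $\gr_J$ be the quotient of this submodule by its $\prod_Jy_j$-power torsion. By Proposition \ref{sym} and \eqref{tf}, these submodules give an $x$-stable filtration of $N(\cF_n)$ with quotients $\gr_J$. Moreover $\gr_J$ has the same bigraded dimension as $N^t(\cF_I)\otimes N^f(\cF_J)$.

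Let $I,J$ be non-empty. Lemma \ref{acyclic}(ii) and the action of $W$ give an $x$-linear map
$$
\gr_J\to N^t(\cF_I)\otimes N^f(\cF_J).
$$
By (GL2), each element of the Mellin transform of the cone in that lemma is killed by a power of $\prod_{I\times J}(y_i^2-y_j^2)$. On an element where the $y_i$ with $i\in I$ are nilpotent, this implies $\prod_Jy_j$-power torsion. So the map is injective, hence bijective.

Thus $\gr_J=0$ if $|J|$ is odd. If $|J|$ is even, the dual of $\gr_J$ has depth at least $2+1$, by induction and Theorem \ref{massthm}(ii). These modules filter the quotient of $\bigoplus_{m\geq2}N_m$ by $\gr_\emptyset=N^t(\cF_n)$. The dual of $\bigoplus_{m\geq2}N_m$ has depth at least $2$. The long exact sequence of local cohomology finishes the proof.
\end{proof}

\begin{proposition}\label{order}
For all $i$ there is an exact sequence
$$
0\to\cV^i[n]\to\pH^i\cB_n\to\bigoplus_\alpha Q^i_\alpha\to0,
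$$
where $\cV^i$ is a local system on $\bT$ and $Q^i_\alpha[1-n]$ is a unipotent local system on $\bT_\alpha$.
\end{proposition}

\begin{proof}
For odd $n$ this is Proposition \ref{const}. Let $n$ be even, use induction, and fix $\alpha$. Let $P$ be a direct summand of some $\pH^i\cF_n$, and let $\bar P$ be its quotient by its largest $\alpha$-negligible subobject. Let $Q(P)$ be the largest subobject of $\bar P$ supported on $\bT_\alpha$, and put $R(P)=\bar P/Q(P)$. These constructions are additive functors. By Lemma \ref{acyclic}(iii), $P$ is isomorphic, modulo negligible objects, to an object supported on $\bT_\alpha$. So $R(P)$ is negligible.

It suffices to prove that $R(\pH^i\cB_n)=0$ for all $i$ and $\alpha$. Indeed, $\pH^i\cB_n$ then maps onto the sum over $\alpha$ of the sheaves $Q$, and the kernel has only lisse constituents.

\emph{The sheaf $R=R(\pH^i\cB_n)$ is lisse.} Split $\bT=\bT_\alpha\times\Gm$ and write $Q=\cW[n-1]$. The extension $\bar P$ is given by a map $\beta:R|_{\bT_\alpha}\to\cW[n]$. Each constituent of $R$ is a Kummer sheaf on a subtorus which $\chi_\alpha$ maps onto $\Gm$. So $\chi_{\alpha!}(R\otimes(\cW^\vee\boxtimes\Lambda))$ has lisse cohomology sheaves, and they vanish above degree $n-2$. Let $\cU$ be the one in degree $n-2$. By duality, its stalk at $1$ is dual to $\Hom^0(R|_{\bT_\alpha},\cW[n])$.

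Adjunction gives a map $R\to(\cW\boxtimes\cU)[n]$, and $\beta$ factors through its restriction to $\bT_\alpha$. The extension therefore splits over the kernel of this map. As $\bar P$ has no negligible subobject, the kernel is zero. So $R$ is lisse.

\emph{It is zero.} Consider a summand $\boxtimes\,\pH^{i_I}\cB_I$ with more than one block. It is negligible unless $\alpha$ cuts each block into equal halves. In that case it has, by induction, a quotient supported on $\bT_\alpha$ with negligible kernel. In either case the functor $R$ kills it. So $R(\pH^i\cF_n)\cong R(\pH^i\cB_n)$. These are lisse, and their ranks are bounded independently of $i$, by Proposition \ref{sym}.

The functor $N^n$ is right exact on perverse sheaves. Hence $\bigoplus_iN^n(R(\pH^i\cF_n))$ is a quotient $\Lambda[x]$-module of $N^t(\cF_n)$, of bounded dimension in each degree. Suppose that it is non-zero. Then the dual $M$ of $N^t(\cF_n)$ has a cyclic graded submodule $M'\neq0$ of Krull dimension at most $1$. By Lemma \ref{depth}, a general linear form $\xi$ in the $x_i$ is injective on $M'$, and ${\rm Ext}^1(M'/\xi M',M)=0$. So $\xi$ is surjective on $\Hom(M',M)$. This module is non-zero and bounded below in degree, a contradiction.

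Hence $R(\pH^i\cF_n)$ has no constituent $\Lambda[n]$. It is invariant under twisting by $\cL_-$, so it is zero.
\end{proof}

\section{Orientation cover of non-orientable surfaces}\label{cover}

\subsection{Vanishing cycles}

Let $n=2k$ and let $\alpha$ be standard. Its stabilizer in $S_n$ is $W_\alpha=(S_k\times S_k)\rtimes\langle\tau\rangle$.

\begin{proposition}\label{vanishing}
We have $Q^i_\alpha\cong\pH^i\tilde\cB_n$. If $k\geq2$, the isomorphism is $W_\alpha$-equivariant.
\end{proposition}

\begin{proof}
Both sides are lisse on $\bT_\alpha$, so we may work near its generic point. Let $\phi$ denote vanishing cycles along $\chi_\alpha=1$, normalized to be $t$-exact. Near the generic point, $\phi$ kills negligible complexes and all summands with more than one block. So Lemma \ref{acyclic}(iii) gives an isomorphism $\phi\cF_n\cong\tilde\cF_n$ there, which proves the first assertion. Inertia acts trivially, so $\tau$ acts on $\phi\cF_n$ although it inverts $\chi_\alpha$.

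If $k\geq2$, the generic point is regular. Over the regular locus, $\fX=[h^{-1}(\bT^{rs})/\bT]$ is \'etale over $[\GL_n^r/\GL_n]$, and $S_n$ acts by conjugation. Our isomorphism commutes with $S_k\times S_k$, which preserves $\fY$. It remains to treat $\tau$.

Put $f=\chi_\alpha\circ\pi$, $\eta={\rm diag}(1_k,-1_k)$ and $d=(r-1)k^2$. Then $d\log f={\rm tr}(\eta h^{-1}dh)$. The derivative in $g_r$ vanishes exactly when $\eta g_r+g_r\eta=0$. In that case $g_r^2$ commutes with $\eta$, and we can continue with $g_{r-1}$, and so on. So the critical scheme of $f$ is
$$
\fC=\{\eta g_i=-g_i\eta\text{ for all }i\},
$$
the regular part of the stack of case (II). It is smooth of dimension $2d$, and $\dim\fX=4d$. So the Hessian is non-degenerate on the normal bundle of $\fC$. We have $f=1$ on $\fY$, which is an affine bundle of rank $d$ with section $\fC$.

Locally, then, $f-1=\sum_{i=1}^du_iv_i$ and $\fY=\{u=0\}$. Thus $\phi_f\Lambda$ is a shifted local system of rank one on $\fC$. Restriction to $\fY$, followed by integration along its fibres, is an isomorphism $\phi_f\Lambda\cong\Lambda_\fC[-2d](-d)$. After applying $\pi_!$, this isomorphism is the composite of the base change map $\pi_!\phi_f\Lambda\to\phi\pi_!\Lambda$ with our isomorphism. So the base change map is an isomorphism, and it commutes with $\tau$.

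We are left with comparing the trivializations of $\phi_f\Lambda$ given by $\fY$ and $\tau\fY$. The orthogonal group of a quadratic form acts on its vanishing cohomology by the determinant. So the two trivializations differ by $(-1)^{d-j}$, where $j$ is the dimension of the intersection of the two maximal isotropic subspaces.

At a point $g_i=\left(\begin{smallmatrix}0&b_i\\c_i&0\end{smallmatrix}\right)$ of $\fC$, this intersection consists of the variations ${\rm diag}(a_i,a_i')$ with $c_ia_i+a_i'c_i=0=a_ib_i+b_ia_i'$ for all $i$. Equivalently, $a_i$ commutes with $b_ic_i$ and determines $a_i'$. The centralizer of a $k\times k$ matrix has dimension congruent to $k$ modulo $2$. So $j\equiv rk$, and the sign is $(-1)^k$. This is the sign of $\tau$ in $S_n$, and it cancels against the twist by $\sgn$ in $\cF_n$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proof}

For a sequence $M=(M_n)$ of representations of the groups $W$, put
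$$
\langle M\rangle=\sum_{n\geq1}[M_n^W]\,T^n,\qquad
\langle M\rangle'=\sum_{n\geq1}z^{-2n}[M_n^W]\,T^n .
$$
Taking invariants turns the sums over $\fp$ into symmetric algebras. By \eqref{stalk} and Proposition \ref{sym}, we must show that $\langle\cB|_1\rangle=\mathbb W_\varrho$, where $|_1$ denotes the stalk at $1$. Theorem \ref{massthm}, Proposition \ref{sym} and \eqref{tfsym} give
\begin{equation}\label{logs}
\langle N(\cB)\rangle'=\Log\Omega,\qquad
\langle N^f(\cB)\rangle'=\Log\Omega_0,\qquad
\langle N(\tilde\cB)\rangle'=\Log\tilde\Omega .
\end{equation}
The Mellin transform of $\Lambda_{\bT_\alpha}$ is a polynomial ring in one variable, on which $\tau$ acts by $-1$. By \eqref{subtorus} its class is $z^{2n-2}/(1-\epsilon w^2)$. So Proposition \ref{const} gives
\begin{equation}\label{orient}
\langle\tilde\cB|_1\rangle=z^2(1-\epsilon w^2)\Log\tilde\Omega .
\end{equation}

In each rank put $\cV=\bigoplus_i\cV^i[n-i]$ and $\cQ=\bigoplus_{i,\alpha}Q^i_\alpha[-i]$. The group $W$ permutes the $\alpha$ transitively. By Proposition \ref{vanishing},
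\begin{equation}\label{Q}
\langle N(\cQ)\rangle'=(\Log\tilde\Omega)_+,\qquad
\langle\cQ|_1\rangle=\big(z^2(1-\epsilon w^2)\Log\tilde\Omega\big)_+,
\end{equation}
except possibly for the coefficient of $T^2$.

By Proposition \ref{order}, the stalk of $\pH^i\cB_n$ at $1$ consists of $\cV^i|_1$ in degree $-n$ and the stalks of the $Q^i_\alpha$ in degree $1-n$. The perverse spectral sequence has two adjacent columns, so it degenerates. Hence
$$
\langle\cB|_1\rangle=\langle\cV|_1\rangle+\langle\cQ|_1\rangle .
$$
Each $\cV^i$ is the sum of a unipotent local system and its twist by $\cL_-$, and $N$ sees only the first. So $\langle\cV|_1\rangle=2\langle N(\cV)\rangle'$. Applying $N$ to Proposition \ref{order} and using \eqref{tf}, we get the exact sequence
$$
0\to N^f(\cB)\to N(\cQ)\to N(\cV)[1]\to N^t(\cB)[1]\to0 .
$$
Therefore
$$
\langle\cB|_1\rangle=2\langle N(\cB)\rangle'+2(s-1)\langle N^f(\cB)\rangle'-2s\langle N(\cQ)\rangle'+\langle\cQ|_1\rangle .
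$$
By \eqref{logs} and \eqref{Q} this equals $\mathbb W_\varrho$, except possibly for the coefficient of $T^2$.

Let $n=2$. The stalks of $\cQ$ and $\tilde\cB_2$ agree if we forget $\tau$, and the second has class $z^2(z-w)^{r-1}(z-\epsilon w)^{r-1}/(z^2-1)$. Both are finite-dimensional representations of $\tau$ tensored with $H_c^*({\rm B}\Gm)$. So their classes differ by $(1-\epsilon)\Delta/(z^2-1)$, for a homogeneous polynomial $\Delta(z,w)$. The resulting error in \eqref{rank2} is
$$
\left(1-\frac{2w}{z(1+w^2)}\right)\frac{\Delta}{z^2-1}.
$$
Put $z=1/w=\sqrt q$. The right side of \eqref{rank2}, multiplied by $q^{2\varrho}$, becomes
$$
2(q^\varrho+1)\big((q-1)(q^2-1)\big)^\varrho+\tfrac{q-1}2\big(q(q-1)^2\big)^\varrho+\tfrac{q-1}2\big(q(q^2-1)\big)^\varrho .
$$
This is the sum of $(|\GL_2(\mathbb F_q)|/\chi(1))^\varrho$ over the real irreducible characters $\chi$ of $\GL_2(\mathbb F_q)$. By \cite[\S\S2.2--2.3]{LRV} it is the $E$-series of $\cM_{\varrho,2}$. So the error vanishes at $zw=1$, and $\Delta(z,1/z)=0$. Since $\Delta$ is homogeneous, $\Delta=0$.\qed

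\end{document}
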